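# Five states suffice: When does four-dimensional $\mathbb Z_N$ lattice gauge theory have a Coulomb phase?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that four-dimensional $\mathbb Z_N$ lattice gauge theory with the Villain action has an intermediate Coulomb phase for every $N\ge5$. On an explicit interval around the self-dual coupling, Wilson and 't Hooft loops both obey a perimeter law, and a local gauge-invariant observable has a non-summable two-point function. This phase was predicted in 1979 and had been established only for large $N$. For the group $U(1)$ we obtain deconfinement for all $\beta\ge0.793$.

## 1. Introduction

A lattice gauge theory with a finite abelian group confines at strong coupling and freezes at weak coupling. Correlations decay exponentially in both regimes. In four dimensions, the group $\mathbb Z_N$ is expected to produce a third regime in between, with a massless photon, although the model has no continuous variable. We study how large $N$ has to be for this to happen.

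### 1.1. Questions

The Villain model assigns a variable $\theta\in\frac1N\mathbb Z/\mathbb Z$ to each edge of $\mathbb Z^4$. A plaquette $p$ has the weight $\vartheta_K(d\theta(p))$, where
$$\vartheta_K(s)=\sum_{l\in\mathbb Z}e^{-\pi K(s+l)^2},\qquad K=2\pi\beta ,$$
and $\beta=g^{-2}$ is the usual inverse coupling. The case $N=\infty$ is the $U(1)$ theory. For finite $N$, duality exchanges $K$ with
$$K^*=N^2/K .$$

The third phase was predicted by Elitzur, Pearson and Shigemitsu [7], by Horn, Weinstein and Yankielowicz [15], and by Ukawa, Windey and Guth [21]. The simulations of Creutz, Jacobs and Rebbi [5], made with the Wilson action, found it for $N\ge5$. Two questions arise.

* **(Q1)** Does the Villain model have a massless phase, in which neither electric nor magnetic charges are confined, for every $N\ge5$?
* **(Q2)** Can deconfinement in the $U(1)$ theory be proved at $K=5$, the self-dual coupling for $N=5$?

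### 1.2. State-of-the-art

By duality and correlation inequalities, the existence of three phases follows once the $U(1)$ theory is deconfined at some $K<N$, see [7]. Guth [14] proved deconfinement for $g^2<0.168$, that is, for $\beta$ larger than about $5.95$. He deduced three phases for $N>37$.

Fröhlich and Spencer [10] established the massless $U(1)$ phase for large $\beta$, and the intermediate $\mathbb Z_N$ phase for large $N$, by renormalizing the monopole gas. King [16] treated the $U(1)$ theory with the Wilson action, and Garban and Sepúlveda [11] refined the estimates for Wilson loops. These results also concern large $\beta$. Simulations place the transition of the $U(1)$ Villain model near $\beta=0.65$ [17].

For small $N$, a Coulomb phase can be produced by changing the action so that monopoles are suppressed [18]. For the unmodified models we know of no proof, and the recent literature relies on simulations [12, 18, 22].

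## 2. Our contributions

We answer both questions affirmatively. Throughout the paper,
$$K_0=4.98 .$$

### 2.1. The model

A $k$-form is a function on oriented $k$-cells that changes sign with the orientation. We write $d$ for the coboundary, $d^*$ for its adjoint (the boundary operator), and $(\cdot,\cdot)$ and $\|\cdot\|$ for the $\ell^2$ inner product and norm. The Hodge star $\star$ maps $k$-forms isometrically to $(4-k)$-forms on the dual lattice. It exchanges $d$ and $d^*$ up to signs. We put $\mathrm e(s)=e^{2\pi is}$.

Let $\mathbb A_N=\frac1N\mathbb Z$ and $\mathbb A_\infty=\mathbb R$. In a box $\Lambda$, a configuration is a pair of a 1-form $\theta$ with values in $\mathbb A_N/\mathbb Z$ and a real 2-form $F\equiv d\theta\pmod 1$. Its weight is $e^{-\pi K\|F\|^2}$. Summation over $F$ gives the Villain model with free boundary conditions.

The infinite-volume limit exists (Section 3) and is denoted by $\langle\cdot\rangle_{N,K}$. We write $\mathbb P$ for its probabilities and $O_x$ for the translate of an observable $O$ by $x$.

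Let $\Sigma$ be the indicator 2-form of an $R\times T$ rectangle in a coordinate plane. The *Wilson loop* is
$$W_{N,K}(R,T)=\langle \mathrm e((F,\Sigma))\rangle_{N,K}=\langle \mathrm e((\theta,d^*\Sigma))\rangle_{N,K}.$$
For finite $N$, let $\star\Sigma^*$ be such a rectangle in the dual lattice. The *'t Hooft loop* is
$$H_{N,K}(R,T)=\lim_{\Lambda\uparrow\mathbb Z^4}\frac{Z_\Lambda(\Sigma^*/N)}{Z_\Lambda(0)},\qquad Z_\Lambda(s)=\sum_\theta\prod_{p\subset\Lambda}\vartheta_K\big(d\theta(p)+s(p)\big).$$

### 2.2. The Coulomb phase

Our main result answers (Q1).

**Theorem 2.1.** *Let $5\le N<\infty$ and $K_0\le K\le N^2/K_0$.*

1. *There is an absolute constant $C$ such that, for all $R,T\ge1$,*
$$W_{N,K}(R,T)\ge e^{-C(R+T)},\qquad H_{N,K}(R,T)\ge e^{-C(R+T)} .$$
2. *There is a bounded gauge-invariant function $O$ of finitely many edge variables, with mean zero, such that*
$$\sum_{x\in\mathbb Z^4}|\langle O\,O_x\rangle_{N,K}|=\infty .$$

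The interval contains the self-dual point $K=N$ in its interior. Wilson loops obey an area law for small $K$ [19], and by duality 't Hooft loops do so for large $K$. The model therefore has at least three phases. Part 2 shows that the middle one has no mass gap.

The next result answers (Q2).

**Theorem 2.2.** *Let $N=\infty$ and $K\ge K_0$. Then the bound on $W_{N,K}$ and part 2 of Theorem 2.1 hold. In particular, they hold for all $\beta\ge0.793$.*

We make no claim about $N\le4$ or about the Wilson action.

### 2.3. Monopoles

The *monopole form* $m=dF$ is integer-valued and closed. Hence $j=\star m$ is a divergence-free integer current on the dual lattice. A *cluster* $\Gamma$ is a connected component of the set of edges on which $j\neq0$. Let $B_\Gamma$ be the smallest rectangular box containing $\Gamma$. The *size* $D(\Gamma)$ is the length of its longest side.

**Theorem 2.3.** *Let $2\le N\le\infty$ and $K\ge K_0$. A given dual vertex lies in a cluster of size at least $n$ with probability at most $C\cdot0.995^{n/2}$, where $C$ is an absolute constant.*

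This is the only step in which the numerical value of $K_0$ matters.

### 2.4. Methods

The heuristic that the transition is governed by the energy and entropy of monopole lines is due to Banks, Myerson and Kogut [4]. We use Poisson summation to bound the probability of a line by roughly $e^{-\pi K/8}$ per edge. A line has at most seven continuations, and $7e^{-5\pi/8}=0.982\ldots$ Antiparallel strands attract each other, so we have to show that self-avoidance compensates for this attraction.

The remaining margin is very small. We therefore pass from small clusters to the Coulomb phase by arguments that need no further smallness. The main one is an infrared bound for arbitrary local observables that are odd under a reflection.

We use the correlation inequalities of Ginibre [13] and of Regev and Stephens-Davidowitz [20], the latter as applied to Villain models in [2]. We also use reflection positivity [8, 19]. Spectral representations for coordinate and diagonal reflections appear, for spin two-point functions, in [1]. The trial state in Section 6 is a variant of Dirac's dressed charge, whose lattice version was studied in [9].

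## Outline

Section 3 collects the Gaussian inequalities, duality and reflection positivity. Theorem 2.3 is proved in Section 4, and the infrared bound in Section 5. Section 6 contains the perimeter laws, and Section 7 the absence of a mass gap.

## 3. Gaussian measures and reflections

### 3.1. Poisson summation and comparison

Let $L$ be a closed subgroup of a Euclidean space. Let $\langle\cdot\rangle_{L,K}$ be the probability measure with density proportional to $e^{-\pi K\|x\|^2}$ with respect to Haar measure on $L$. Put $L^*=\{y:(x,y)\in\mathbb Z\text{ for all }x\in L\}$. Poisson summation gives
$$f(h):=\langle \mathrm e((x,h))\rangle_{L,K}=e^{-\pi\|h\|^2/K}\,\langle e^{2\pi(y,h)/K}\rangle_{L^*,1/K}. \tag{3.1}$$
Jensen's inequality and analytic continuation in $h$ yield
$$f(h)\ge e^{-\pi\|h\|^2/K},\qquad \langle e^{2\pi(x,h)}\rangle_{L,K}\le e^{\pi\|h\|^2/K}. \tag{3.2}$$
The terms of second order in (3.1) yield
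$$2\pi K\langle(x,h)^2\rangle_{L,K}+\frac{2\pi}K\langle(y,h)^2\rangle_{L^*,1/K}=\|h\|^2 . \tag{3.3}$$

For a discrete group $L$, let $\rho(z)=\sum_{x\in L}e^{-\pi K\|x+z\|^2}$. The main inequality of [20] states that
$$\rho(z)^2\rho(z')^2\le\rho(0)^2\rho(z+z')\rho(z-z') . \tag{3.4}$$
The following lemma collects known consequences of [13, 20].

**Lemma 3.1.**

1. *We have $f(h+h')\ge f(h)^2f(h')^2$.*
2. *If $L$ is discrete, the variance of $(x,h)$ under the Gaussian measure on any coset of $L$ is at least $\langle(x,h)^2\rangle_{L,K}$.*
3. *Let $A$ be a linear map with $A(L)\subset L'$ and $K'\|Ax\|^2\le K\|x\|^2$. Then*
$$\langle \mathrm e((Ax,h))\rangle_{L,K}\ge\langle \mathrm e((x',h))\rangle_{L',K'},\qquad \langle(Ax,h)^2\rangle_{L,K}\le\langle(x',h)^2\rangle_{L',K'} .$$

*Proof.* For a lattice, part 1 follows from (3.4) for $L^*$, together with (3.1) and $f\le1$. Closed subgroups are limits of lattices.

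For part 2, expand (3.4) to second order in $z'$. This gives $\partial_h^2\log\rho(z)\ge\partial_h^2\log\rho(0)$. The left side equals $-2\pi K\|h\|^2$ plus $4\pi^2K^2$ times the variance on $L+z$.

For part 3, consider a weight $e^{-\pi Q}$ on a discrete group $G$ and a linear form $\lambda$. We claim that $\langle\cos\lambda\rangle$ increases with the quadratic form $Q$. Take two independent samples, with sum $u$ and difference $v$. The derivative of $\langle\cos\lambda\rangle$ in the direction of a positive semidefinite form $q$ is
$$\pi\big\langle\sin\tfrac{\lambda(u)}2\,\sin\tfrac{\lambda(v)}2\;q(u,v)\big\rangle .$$
Given their common class modulo $2G$, the vectors $u$ and $v$ are independent and identically distributed. The derivative is thus nonnegative. Riemann sums extend the claim to closed subgroups.

On $L\times L'$, compare $Q_0=\varepsilon K\|x\|^2+(1-\varepsilon)K'\|x'\|^2$ with
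$$Q_0+(1-\varepsilon)\big(K\|x\|^2-K'\|Ax\|^2\big)+t\|x'-Ax\|^2 .$$
Letting $t\to\infty$ and then $\varepsilon\to0$ proves the first inequality. The second follows by expansion at $h=0$. ∎

### 3.2. The infinite-volume limit and duality

Since a box is contractible, the law of $F$ in $\Lambda$ is the Gaussian measure on
$$L_N(\Lambda)=\{F\text{ with values in }\mathbb A_N:\ dF\text{ is integer-valued}\}.$$
Given $F$, the form $\theta$ is uniform on a gauge orbit.

Apply Lemma 3.1(3) to restriction maps. It shows that $\langle\mathrm e((F,h))\rangle$ increases with $\Lambda$. By (3.2), the measures converge as $\Lambda\uparrow\mathbb Z^4$, together with all moments. The limit satisfies (3.2) and Lemma 3.1(1). It is invariant under all lattice automorphisms and under $(\theta,F)\mapsto(-\theta,-F)$. The inclusion $L_N\subset L_\infty$ gives
$$W_{N,K}\ge W_{\infty,K_0}\qquad(K\ge K_0). \tag{3.5}$$

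Let $\Lambda^*$ be the dual box whose vertices are the centres of the 4-cells of $\Lambda$.

**Lemma 3.2.** *Let $L$ be a closed group of 2-forms $F^*$ on $\Lambda$ for which $d^*F^*$ is integer-valued. If $h$ is supported in the interior of $\Lambda$, then*
$$\langle \mathrm e((F^*,h))\rangle_{L,K^*}\ge\langle \mathrm e((F,\star h))\rangle_{L_\infty(\Lambda^*),K^*},\qquad \langle(F^*,h)^2\rangle_{L,K^*}\le\langle(F,\star h)^2\rangle_{L_\infty(\Lambda^*),K^*}.$$
*Moreover, the limit $H_{N,K}$ exists and satisfies $H_{N,K}\ge W_{\infty,K^*}$.*

*Proof.* The two inequalities are Lemma 3.1(3) for the map $F^*\mapsto(\star F^*)|_{\Lambda^*}$.

The discrete Fourier transform maps the samples of a periodized function to the samples of its periodized Fourier transform [6, Lemma 4.2]. For a Gaussian, this identity reads
$$\vartheta_K(s/N)=K^{-1/2}\sum_{k\bmod N}\vartheta_{K^*}(k/N)\,\mathrm e(ks/N),\qquad s\in\mathbb Z .$$
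Insert it for each plaquette and sum over $\theta$. We obtain
$$Z_\Lambda(\Sigma^*/N)/Z_\Lambda(0)=\langle\mathrm e((F^*,\Sigma^*))\rangle_{L,K^*},$$
where $L$ consists of the $\mathbb A_N$-valued forms with integer $d^*F^*$. Extension by zero and Lemma 3.1(3) show that this ratio decreases with $\Lambda$. The first inequality of the lemma bounds it from below. ∎

### 3.3. Reflection positivity

A *mirror* is a hyperplane $x_i=s$ or $x_i\pm x_l=s$ with $s\in\mathbb Z$ and $i\ne l$. If $r$ is the associated reflection, put $\Theta A(\theta,F)=\overline{A(r^*\theta,r^*F)}$.

**Lemma 3.3.** *If $A\in L^2$ depends only on the cells in one closed side of a mirror, then $\langle A\,\Theta A\rangle\ge0$. If $B$ depends only on the other closed side, then*
$$|\langle AB\rangle|^2\le\langle A\,\Theta A\rangle\,\langle B\,\Theta B\rangle . \tag{3.6}$$

*Proof.* By approximation, it suffices to consider a symmetric box. Condition on the variables in the mirror. For a coordinate mirror, the two sides are then independent mirror images.

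A diagonal mirror also cuts some plaquettes. The boundary of such a plaquette is $b-rb$, where $b$ is a path of two edges on one side. Summing over its value of $F$ gives
$$\vartheta_K\big(\theta(b)-\theta(rb)\big)=K^{-1/2}\sum_{k\in\mathbb Z}e^{-\pi k^2/K}\,\mathrm e(k\theta(b))\;\Theta\,\mathrm e(k\theta(b)).$$
In both cases $\langle A\,\Theta A\rangle$ is a positive combination of squared moduli. The Cauchy–Schwarz inequality gives (3.6). ∎

## 4. Monopole clusters

From now on, $K\ge K_0$.

### 4.1. The probability of a path

Let $\gamma$ be a self-avoiding path in the dual lattice, with vertices $x_0,\dots,x_n$ and directed edges $\gamma_l=(x_{l-1},x_l)$. We call $\gamma$ *occupied* if $j(\gamma_l)\ge1$ for all $l$.

For $l\ge2$, the edge $\gamma_l$ is a *turn* if it is perpendicular to $\gamma_{l-1}$, and *straight* otherwise. Two directed edges *touch* if they are opposite sides of a plaquette and point in opposite directions. Let $k_l\in\{0,\dots,6\}$ be the number of earlier edges of $\gamma$ that touch $\gamma_l$. Put
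$$\kappa=\frac{\pi K_0}{64},\qquad q_k=e^{-\kappa(1-k/8)^2},\qquad z_l=\begin{cases}q_{k_l}^8&\text{if }\gamma_l\text{ is a turn},\\ q_{k_l}^9\,q_{k_{l-1}}&\text{if }\gamma_l\text{ is straight}.\end{cases}$$

**Lemma 4.1.** *We have $\mathbb P(\gamma\text{ is occupied})\le z(\gamma):=\prod_{l=2}^nz_l$.*

*Proof.* Put $\alpha_l=1-k_l/8$. Let $A$ be the 1-form that equals $\alpha_l/8$ on $\gamma_l$ and vanishes off the path. By (3.2), $\langle e^{2\pi K_0(j,A)}\rangle\le e^{\pi K_0\|dA\|^2}$. If $\gamma$ is occupied, then $(j,A)\ge\sum_l\alpha_l/8$. Markov's inequality gives
$$\mathbb P(\gamma\text{ is occupied})\le\exp\Big(-\kappa\Big(16\sum_l\alpha_l-64\|dA\|^2\Big)\Big).$$

Each edge lies in six plaquettes. Two edges of $\gamma$ on a common plaquette either form a turn, or touch, or are parallel with the same direction. Their cross term in $\|dA\|^2$ is positive in the first two cases and negative in the third. Let $t_l$ indicate a turn, with $t_1=0$. Since $0<\alpha_l\le1$,
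$$64\|dA\|^2\le\sum_l\big(6\alpha_l^2+2t_l\alpha_l\alpha_{l-1}+2k_l\alpha_l\big).$$
We have $16\alpha_l-2k_l\alpha_l=16\alpha_l^2$, and therefore
$$16\sum_l\alpha_l-64\|dA\|^2\ge10\alpha_1^2+\sum_{l\ge2}\big(10\alpha_l^2-t_l(\alpha_l^2+\alpha_{l-1}^2)\big).$$
The summand with index $l$ equals $-\kappa^{-1}\log z_l+\alpha_l^2-\alpha_{l-1}^2$. The claim follows because $9\alpha_1^2+\alpha_n^2\ge0$. ∎

### 4.2. Summation over paths

A visited neighbour of the endpoint increases the weight of at most one continuation, and it forbids another. The next proof turns this observation into a contraction.

**Lemma 4.2.** *The sum of $z(\gamma)$ over all self-avoiding paths with $n$ edges and a given initial vertex is at most $C\cdot0.995^n$.*

*Proof.* An *extension* of $\gamma$ is an edge $b$ from $x_n$ to an unvisited vertex. If $\gamma_l$ touches $b$, then $x_l$ is a neighbour of $x_n$. Each $\gamma_l$ touches at most one extension. Call $b$ a *U-turn* if it touches $\gamma_{n-1}$. In that case both $b$ and $\gamma_n$ are turns.

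Assign to each extension a value $v(b)$ as follows.

* Start with $1$ if $b$ is a turn, and with $0.6+0.025k_n$ if $b$ is straight.
* Add $0.4$ if $b$ is a U-turn.
* Add $0.6$ for each $l\le n-2$ such that $\gamma_l$ touches $b$.

Let $\Psi(\gamma)=\sum_bv(b)$. To bound $\Psi(\gamma)$, set aside the term $0.4$ and consider the seven neighbours of $x_n$ other than $x_{n-1}$. An unvisited neighbour contributes its starting value. A visited neighbour $x_l$ contributes at most $0.6$, through the edge $\gamma_l$.

Six of these neighbours lie in directions perpendicular to $\gamma_n$. At least $k_n$ of the six are visited, namely the initial vertices of the edges that touch $\gamma_n$. Hence
$$\Psi(\gamma)\le B_{k_n}+0.4\cdot\mathbf 1\{\gamma\text{ has a U-turn extension}\},\qquad B_k=6.6-0.375k. \tag{4.1}$$
The indicator vanishes if $\gamma_n$ is straight. It also vanishes if $\gamma_n$ is itself a U-turn, since a second U-turn would end at $x_{n-3}$.

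We claim that, whenever $\gamma$ is extended by $b=\gamma_{n+1}$,
$$z_{n+1}\Psi(\gamma b)\le0.995\,v(b). \tag{4.2}$$
By (4.1), it suffices that each entry of the following table is at most $0.995$ times the expression in the last column. Here $\kappa=0.244455\ldots$, and all entries are rounded up.

| | $k=0$ | $1$ | $2$ | $3$ | $4$ | $5$ | $6$ | lower bound for $v(b)$ |
|---|---|---|---|---|---|---|---|---|
| $q_k^8(B_k+0.4)$ | 0.991 | 1.483 | 2.081 | 2.737 | 3.374 | 3.893 | 4.204 | $1+0.6k$ |
| $q_k^8B_k$ | – | 1.393 | 1.948 | 2.551 | 3.128 | 3.589 | 3.850 | $0.8+0.6k$ |
| $q_k^9B_k$ | – | 1.156 | 1.698 | 2.319 | 2.943 | 3.468 | 3.792 | $0.6+0.6k$ |
| $q_0^9B_0\,q_k$ | 0.573 | 0.607 | 0.638 | 0.665 | 0.688 | 0.707 | 0.721 | $0.6+0.025k$ |

In the first three rows $k=k_{n+1}$. They cover, in order, the turns that are not U-turns, the U-turns, and the straight edges with $k_{n+1}\ge1$. The last row covers the straight edges with $k_{n+1}=0$, and there $k=k_n$. This proves (4.2).

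Let $Z_n=\sum z(\gamma)\Psi(\gamma)$, summed over the paths with $n$ edges. By (4.2), $Z_{n+1}\le0.995Z_n$. Since $z_{n+1}\le1$ and $v(b)\ge0.6$, the sum of $z$ over the paths with $n+1$ edges is at most $Z_n/0.6$. ∎

*Proof of Theorem 2.3.* By Lemmas 4.1 and 4.2, the set of vertices that can be reached from a given vertex along occupied paths is almost surely finite. No edge carries positive current out of this set. Since $j$ is divergence-free, it vanishes on every edge leaving the set, so the set is the whole cluster. If its size is at least $n$, an occupied path with $\lceil n/2\rceil$ edges starts at the given vertex. ∎

### 4.3. Filling the clusters

Let $m_\Gamma$ be the part of $m$ that belongs to a cluster $\Gamma$. It is a closed 3-form. A *filling* of $\Gamma$ is a 2-form with coboundary $m_\Gamma$, supported on plaquettes with centres in $B_\Gamma$.

In dual terms, a filling is a surface in $B_\Gamma$ that spans the current. Join each vertex of $B_\Gamma$ to a corner by changing the coordinates in a fixed order. An edge and the two paths from its endpoints bound a strip of at most $3D(\Gamma)$ plaquettes. Hence there is an integer filling of norm at most $3D(\Gamma)\|m_\Gamma\|_1$. Two fillings differ by $d\alpha$, where $\alpha$ is supported on edges with centres in $B_\Gamma$.

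Let $S_\Gamma$ be the real filling of least $\ell^2$ norm. This choice commutes with lattice automorphisms and with $m\mapsto-m$. Put
$$S^D=\sum_{D(\Gamma)=D}S_\Gamma,\qquad S^{\le D}=\sum_{D'\le D}S^{D'},\qquad S=\sum_DS^D .$$

Let $p$ be a plaquette based at the origin. Then $S^D(p)$ depends only on $m$ in $[-D-1,D+1]^4$. It is bounded by $3D$ times the $\ell^1$ norm of $m$ in this box, and it vanishes unless the box contains a cluster of size $D$. The fourth moments of $m$ are bounded by (3.2). Theorem 2.3 and the Cauchy–Schwarz inequality give
$$\|S^D(p)\|_{L^2}\le Ce^{-cD}. \tag{4.3}$$
Thus $S$ is well defined, and $dS=m$.

## 5. An infrared bound for odd observables

Call a function $Y$ of $m$ *$i$-odd* if it changes sign when $m$ is pulled back by the reflection $x_i\mapsto1-x_i$. For example, $S^D(p)$ is $i$-odd if $p$ is based at the origin and has a side in direction $i$.

For a finitely supported function or form $g$, define
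$$\|g\|_*=\|g\|+\|\Delta g\|_1,$$
where $\Delta$ is the Laplacian of the underlying lattice, acting on each component.

**Proposition 5.1.** *Let $Y\in L^2$ be real and $i$-odd, and let it depend only on $m$ in $[-R,R]^4$, where $R\ge1$ is an integer. Let $\mathbb L$ be $\mathbb Z^4$ or a coordinate hyperplane of $\mathbb Z^4$ that contains $e_i$. For all finitely supported $g$ on $\mathbb L$,*
$$\Big\|\sum_{x\in\mathbb L}g(x)Y_x\Big\|_{L^2}\le CR^2\,\|Y\|_{L^2}\,\|g\|_* ,$$
*with an absolute constant $C$.*

*Proof.* We may assume that $i=1$, that $\mathbb L=\mathbb Z^p$ with $p\in\{3,4\}$, and that $\|Y\|_{L^2}=1$. Write
$$G(x)=\langle Y_0Y_x\rangle=\int e^{ik\cdot x}\,d\nu(k),\qquad x\in\mathbb L,$$
where $\nu$ is a probability measure on the torus. Put $M=2R+1$, and let $\nu_M$ be the image of $\nu$ under $k\mapsto Mk$. Its Fourier coefficients are the samples $G(My)$.

We use Hamburger's theorem twice. If $(b_n)_{n\ge0}$ is bounded and the matrix $(b_{n+n'})$ is positive semidefinite, then $b_n=\int\lambda^nd\mu(\lambda)$ for a positive measure $\mu$ on $[-1,1]$.

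*Step 1: monotonicity in $k_1$.* For a finitely supported complex function $h$ on $\mathbb Z^{p-1}$, put
$$Z_n=\sum_yh(y)Y_{(R+Mn,My)},\qquad c_n=\langle Z_n\overline{Z_0}\rangle .$$
For $n\ge0$, the variable $Z_n$ depends only on the side $x_1\ge0$. Oddness gives $\Theta Z_n=-\overline{Z_{-n-1}}$ for the mirror $x_1=0$. By Lemma 3.3, the matrix $(-c_{n+n'+1})_{n,n'\ge0}$ is positive semidefinite. Hence $c_{\pm n}=-\int\lambda^{n-1}d\mu$ for $n\ge1$. For $0<s<1$,
$$\sum_ns^{|n|}c_ne^{-int}=c_0-2s\int\frac{\cos t-s\lambda}{1-2s\lambda\cos t+s^2\lambda^2}\,d\mu(\lambda).$$
The integrand increases with $\cos t$. The left side therefore increases with $|t|\in[0,\pi]$.

After normalization, the left side converges weakly as $s\to1$ to the $k_1$-marginal of $|\hat h|^2\nu_M$. The functions $|\hat h|^2$ are uniformly dense among the nonnegative continuous functions of $k_2,\dots,k_p$. We conclude that
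$$\nu_M(B)\le\nu_M\big(B+\tfrac\pi2e_1\big)\qquad\text{for Borel sets }B\subset\{|k_1|<\pi/4\}. \tag{5.1}$$

*Step 2: bounded density near $\frac\pi2e_1$.* Let $\mathcal U=\{e_1-e_2,\ e_1+e_2,\dots,e_1+e_p\}$. This set spans $\mathbb R^p$. For $u\in\mathcal U$, put $\nabla_uG(x)=G(x)-G(x+2Mu)$.

Consider the mirror $u\cdot x=2R$. Let $A$ and $A'$ be real, of norm one, and dependent only on the side $u\cdot x\ge2R$. Lemma 3.3, Hamburger's theorem and polarization give
$$\langle\Theta A\cdot A'_{lu}\rangle=\int_{[-1,1]}\lambda^l\,d\mu(\lambda),\qquad l\ge0,$$
for a signed measure $\mu$ of total variation at most one.

If $u\cdot x\ge8M$, apply this with $A=\Theta Y_0$ and $A'=Y_{x-nu}$, where $n=\lfloor(u\cdot x-4R)/2\rfloor\ge u\cdot x/4$. We obtain
$$|\nabla_u^5G(x)|\le\max_{|\lambda|\le1}|\lambda|^n(1-\lambda^{2M})^5\le C(M/n)^5 .$$
Since $G$ is even and bounded by one, it follows that $|\nabla_u^5G(x)|\le C(1+|u\cdot x|/M)^{-5}$ for all $x$. The remaining differences shift $x$ by $O(M)$. Choosing the best $u$ for each $y$ gives
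$$\Big|\Big(\prod_{u\in\mathcal U}\nabla_u^5\Big)G(My)\Big|\le C(1+|y|)^{-5}.$$

The right side is summable over $\mathbb Z^p$. Hence the measure $\prod_u(1-e^{2ik\cdot u})^5\,d\nu_M(k)$ has a density bounded by $C$. On $\frac\pi2e_1+[-\frac\pi8,\frac\pi8]^p$, each factor has modulus at least one. Together with (5.1), this shows that $\nu_M$ has a density bounded by $C$ on $[-\frac\pi8,\frac\pi8]^p$.

*Step 3: return to the fine lattice.* For $B\subset[-\frac\pi{8M},\frac\pi{8M}]^p$ we have $\nu(B)\le\nu_M(MB)\le CM^p|B|$. Outside this cube, the symbol of $\Delta$ has modulus at least $cM^{-2}$, so $|\hat g|\le CM^2\|\Delta g\|_1$ there. Therefore
$$\int|\hat g|^2d\nu\le CM^p\|g\|^2+CM^4\|\Delta g\|_1^2 .\qquad∎$$

We apply the proposition to the components of $S^{D'}$ and sum over $D'>D$, using (4.3).

**Corollary 5.2.** *For every finitely supported 2-form $g$ and every $D\ge0$,*
$$\|(S-S^{\le D},g)\|_{L^2}\le Ce^{-cD}\|g\|_* .$$

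## 6. The perimeter law

By (3.5) and Lemma 3.2, the loop estimates in Theorems 2.1 and 2.2 all follow from the estimate for $W=W_{\infty,K_0}$. In this section, therefore, $N=\infty$ and $K=K_0$.

Write $x=(t,y)$ with $t=x_1$ and $y\in\mathbb Z^3$. We regard forms as chains. For a form $w$ on $\mathbb Z^3$, the product form $[s,t]\times w$ satisfies
$$d^*([s,t]\times w)=\{t\}\times w-\{s\}\times w-[s,t]\times d^*w .$$
Let $n=2^J$, and place two charges at $y_\pm=\pm ne_2$. Their world lines carry the phase
$$U_{s,t}=\mathrm e\big((\theta,[s,t]\times(\delta_{y_-}-\delta_{y_+}))\big).$$

### 6.1. One time step

We first show that suitably dressed charges survive one time step with an amplitude bounded below, independently of their distance.

**Proposition 6.1.** *There are $c>0$ and an integer $C_1\ge1$ such that the following holds for all large $J$, with $T=C_1n$. There are functions $\psi$ and $\psi_+$ of modulus one, depending only on $\{t\le0,\ |x_2|\le T\}$ and on $\{t\ge1\}$ respectively, such that*
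$$|\langle\psi\,U_{0,1}\,\psi_+\rangle|\ge c .$$

*Proof.* All constants in this proof are independent of $n$.

*Step 1: a spread-out electric field.* Let $\chi$ be a smooth probability density on $\mathbb R^3$, supported in the ball of radius $1/2$. Choose smooth compactly supported vector fields $V$ and $V'$ with
$$\operatorname{div}V=\chi-\tfrac18\chi(\cdot/2),\qquad\operatorname{div}V'=\chi(\cdot+e_2)-\chi(\cdot-e_2).$$
The field
$$\sum_{k=0}^{J-1}4^{-k}\Big[V\big(2^{-k}(y-y_-)\big)-V\big(2^{-k}(y-y_+)\big)\Big]+n^{-2}V'(y/n)$$
has divergence $\chi(y-y_-)-\chi(y-y_+)$. For an edge $b$ of $\mathbb Z^3$, let $E(b)$ be its flux through the unit square dual to $b$. Then $d^*E=d^*\sigma$, where $\sigma$ is the straight path from $y_-$ to $y_+$.

The term at scale $2^k$ is supported on $O(8^k)$ edges. It has size $O(4^{-k})$, and its second differences have size $O(16^{-k})$. Its $\|\cdot\|_*$ norm is thus $O(2^{-k/2})$. Write $E=E'+E''$, where $E'$ consists of the terms with $k<k_0$. For $J\ge k_0$,
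$$\|E\|+\|E'\|\le C,\qquad\|E''\|_*\le C2^{-k_0/2}. \tag{6.1}$$
The form $E'$ is supported in the union $\mathcal N$ of two cubes of radius $C2^{k_0}$ around $y_\pm$.

Choose a 2-form $w$ on $\mathbb Z^3$, supported in $|y|\le Cn$, with $d^*w=E-\sigma$. Put $a=\mathbb R\times w$. Then $d^*a=\mathbb R\times(\sigma-E)$.

*Step 2: factorization.* Put $I=[0,1]$. Call a cluster *central* if it has a vertex at time $1/2$, and let $m^\circ$ be the sum of $m_\Gamma$ over the central clusters. By Theorem 2.3, almost surely only finitely many central clusters have boxes meeting $\mathbb R\times\{|y|\le Cn\}$. For a finitely supported 2-form $g$, define
$$\eta(g)=\mathrm e\big((F,g)+(m^\circ,a)\big).$$

We claim that
$$\eta(g)=\psi_-\,U_{0,1}\,\psi_+\quad\text{if }g(I\times b)=E(b)\text{ for all edges }b\text{ of }\mathbb Z^3, \tag{6.2}$$
where $\psi_-$ and $\psi_+$ have modulus one and depend only on $\{t\le0\}$ and $\{t\ge1\}$.

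Indeed, $m^\circ=m$ on the support of $I\times w$. Hence
$$(F,I\times E)+(m^\circ,I\times w)=(F,I\times\sigma)+(F,\{1\}\times w)-(F,\{0\}\times w).$$
The factor $\mathrm e((F,I\times\sigma))$ equals $U_{0,1}$ times the phases of the path $\sigma$ at times $0$ and $1$. Moreover, $m^\circ$ on $\{t\le0\}$ is determined by $m$ on $\{t\le0\}$, because a connection can be stopped when it first reaches time $1/2$. The same holds on $\{t\ge1\}$. This proves (6.2).

*Step 3: the distant part of the phase is small.* For each cluster,
$$(m_\Gamma,a)=(S_\Gamma,\mathbb R\times\sigma)-(S_\Gamma,\mathbb R\times E).$$
If $B_\Gamma$ misses the lines $\mathbb R\times\{y_\pm\}$, the first term is the same for all fillings of $\Gamma$. It is then an integer, since there is an integer filling. Put
$$X(b)=\sum_{\Gamma\text{ central}}(S_\Gamma,\mathbb R\times b).$$
We obtain
$$\eta(I\times E'')=\mathrm e(\xi+Y),\qquad\xi=(F,I\times E'')-(X,E''),$$
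where $Y$ is the sum of $(S_\Gamma,\mathbb R\times(\sigma-E'))$ over the central clusters whose boxes meet $\mathbb R\times\mathcal N$.

Split $X=\sum_DX^D$ according to cluster size. Let $b$ be the edge at the origin in a spatial direction $i$. Then $X^D(b)$ is $i$-odd and depends only on $m$ in $[-D-1,D+1]^4$. As in (4.3), its $L^2$ norm is at most $Ce^{-cD}$. Proposition 5.1 on the hyperplane $t=0$, together with (3.3) and (6.1), gives $\|\xi\|_{L^2}\le C2^{-k_0/2}$. Fix $k_0$ so that $\|\xi\|_{L^2}\le1/100$.

*Step 4: removal of the nearby part.* By Theorem 2.3 and a union bound, there is $D_0$ such that, with probability at least $0.99$, all clusters in the definition of $Y$ have size at most $D_0$. On this event, $Y$ agrees with a function of $m$ on a fixed set $\mathcal P$ of cubes within bounded distance of $(0,y_\pm)$. By (3.2), there is an integer $q$ such that $|m|\le q$ on $\mathcal P$ with probability at least $0.99$.

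Thus, with probability at least $0.98$, the phase $\mathrm e(-Y)$ agrees with $\zeta(m)$ for a function $\zeta$ of modulus one on the finite group $(\mathbb Z/(2q+1)\mathbb Z)^{\mathcal P}$. It follows that
$$\operatorname{Re}\langle\eta(I\times E'')\,\zeta(m)\rangle\ge1-\frac{2\pi}{100}-0.04>\frac12 .$$
The discrete Fourier expansion of $\zeta$ has a bounded number of terms, with coefficients of modulus at most one. Hence there is a 3-form $h$, supported on $\mathcal P$ and bounded by one, such that
$$|\langle\eta(g)\rangle|\ge c,\qquad g=I\times E''+d^*h. \tag{6.3}$$

*Step 5: restoration of the factorized form.* In a finite box, the orthogonal projection of $F$ onto the exact forms is Gaussian. It is independent of the complementary projection, which determines $m$. Therefore
$$e^{\pi\|g\|^2/K}\big\langle\mathrm e((F,g))\,\omega(m)\big\rangle$$
does not change when $g$ is replaced by $g+d\alpha$. This holds for every finitely supported 1-form $\alpha$ and every bounded local function $\omega$. It passes to infinite volume, and then to bounded measurable $\omega$.

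Choose $\alpha$ on the edges at time $1$ by
$$\alpha(\{1\}\times b)=E'(b)-(d^*h)(I\times b),$$
and put $g'=g+d\alpha$. Then $g'$ satisfies the condition in (6.2), and $\|g'\|\le C$. By (6.3),
$$|\langle\psi_-U_{0,1}\psi_+\rangle|=|\langle\eta(g')\rangle|\ge e^{-\pi\|g'\|^2/K}\,|\langle\eta(g)\rangle|\ge c' .$$

It remains to localize $\psi_-$. The forms $g'$ and $a$ are supported in $|x_2|\le Cn$. Take an integer $C_1\ge C+3$. Define $\psi$ like $\psi_-$, but test for connection to time $1/2$ only within $|x_2|\le T-1$. If $\psi\ne\psi_-$, then for some $s\ge1$ a cube of $[-s,-s+1]\times w$ belongs to a cluster of size at least $\max(s,n)$. This has probability at most
$$Cn^3\sum_{s\ge1}e^{-c\max(s,n)},$$
which tends to zero. ∎

### 6.2. From one time step to a loop

*Proof of the perimeter laws in Theorems 2.1 and 2.2.* Let $\Theta_s$ belong to the mirror $t=s$, and put
$$a_s=\langle\psi\,U_{0,2s}\,\Theta_s\psi\rangle\ge0 .$$
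Then $a_0\le1$. Proposition 6.1 and (3.6) give $a_1\ge c^2$. For $s\ge1$, inequality (3.6) for the mirror $t=s+1$ gives $a_s^2\le a_{s-1}a_{s+1}$. Therefore $a_T\ge c^{2T}$.

Translate by $-Te_1$, and consider the square $[-n,n]^2$ in the $(x_1,x_2)$-plane. The mirrors $x_1=\pm x_2$ divide space into a left, a bottom, a right and a top quadrant. We can write
$$a_T=\langle A_{\rm left}\,U_{\rm bottom}\,A_{\rm right}\,U_{\rm top}\rangle .$$
Here $U_{\rm bottom}$ and $U_{\rm top}$ are the phases of two sides of the square. The factors $A_{\rm left}$ and $A_{\rm right}$ contain the two copies of $\psi$ and the rest of the world lines. Each of the four factors has modulus one and depends only on its own quadrant.

Let $\Theta$ belong to the mirror $x_1=x_2$. By (3.6),
$$a_T^2\le\big\langle(U_{\rm bottom}\,\Theta U_{\rm bottom})\,(A_{\rm right}\,\Theta A_{\rm right})\big\rangle .$$
The first bracket is the phase of the left and bottom sides of the square, and it depends only on $x_1+x_2\le0$. The second depends only on $x_1+x_2\ge0$. Reflecting in this mirror closes the square, so (3.6) gives
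$$W(2n,2n)\ge a_T^4\ge e^{-Cn}.$$
Since $W>0$, this holds for all powers of two after enlarging $C$.

The argument for $a_s$, with the phase of a straight segment in place of $\psi$, shows that $s\mapsto W(R,2s)$ is log-convex; compare [3]. Its value at $s=0$ is one, so $-s^{-1}\log W(R,2s)$ is nonincreasing. Let $R\le R'$ be even, and let $R_0$ be the power of two with $R_0\le R<2R_0$. Then
$$-\log W(R,R')\le-\frac{RR'}{R_0^2}\log W(R_0,R_0)\le CR' .$$
An arbitrary rectangle arises from one with even sides, possibly empty, by adding at most $R+R'$ plaquettes. Lemma 3.1(1) and (3.2) complete the proof. ∎

## 7. Absence of a mass gap

The 2-form
$$\Phi=F-S$$
is closed. We show that its long-wavelength fluctuations do not vanish, and that this is incompatible with summable correlations.

### 7.1. Incomplete screening

In this subsection, $N=\infty$ and $K\ge K_0$. By (3.3), the quantity
$$\delta_K(g)=\|g\|^2-2\pi K\langle(F,g)^2\rangle_{\infty,K}$$
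is nonnegative.

**Lemma 7.1.** *Let $b$ be a finitely supported 3-form with translates $b_x$. There is a constant $C_b$, depending only on $b$ and $K$, with the following property. If $\lambda$ and $g$ are real and finitely supported, and $Z=\sum_x\lambda(x)\sin2\pi(m,b_x)$, then*
$$|\langle(F,g)Z\rangle|\le C_b\|\lambda\|\big(\delta_K(g)^{1/2}+\|dg\|\big).$$

*Proof.* We work in a finite box and then pass to the limit. Let $\langle\cdot\rangle^*$ be the dual measure in (3.1). Put $h_x=d^*b_x$ and
$$s_x=\sin2\pi(F,h_x),\qquad s_x^*=e^{-\pi\|h_x\|^2/K}\sinh\frac{2\pi(y,h_x)}K,\qquad Z^*=\sum_x\lambda(x)s_x^* .$$
Differentiating (3.1) at $h_x$ in the direction $g$ gives
$$K\langle(F,g)s_x\rangle=(dg,b_x)f(h_x)-\langle(y,g)s_x^*\rangle^* . \tag{7.1}$$
With $\tau=2\pi(h_x,h_{x'})/K$, formula (3.1) also gives
$$\langle s_x^*s_{x'}^*\rangle^*+\langle s_xs_{x'}\rangle=\tfrac12(e^\tau-1)f(h_x+h_{x'})-\tfrac12(e^{-\tau}-1)f(h_x-h_{x'}).$$
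The right side is bounded, and it vanishes when the supports of $h_x$ and $h_{x'}$ are disjoint. Hence
$$\langle(Z^*)^2\rangle^*\le\langle(Z^*)^2\rangle^*+\langle Z^2\rangle\le C_b\|\lambda\|^2 .$$
Multiply (7.1) by $\lambda(x)$ and sum over $x$. The claim follows from the Cauchy–Schwarz inequality and (3.3). ∎

**Proposition 7.2.** *Let $g_\ell=d^*a_\ell$ with finitely supported 3-forms $a_\ell$. Suppose that $\sup_\ell\|g_\ell\|_*<\infty$, that $\liminf\|g_\ell\|>0$, and that $\|dg_\ell\|\to0$. Then $\liminf\delta_K(g_\ell)>0$.*

*Proof.* We have $(F,g_\ell)=(m,a_\ell)=(S,g_\ell)$. Given $\varepsilon>0$, Corollary 5.2 provides $D$ such that $\|(S-S^{\le D},g_\ell)\|_{L^2}\le\varepsilon$ for all $\ell$.

Each of the six components of $S^{\le D}$ at the origin is a function of finitely many values of $m$, and it is odd under $m\mapsto-m$. Periodic functions of these integer variables are dense in $L^2$. The component can therefore be approximated by finite linear combinations of functions $\sin2\pi(m,b)$ of the same variables.

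The component is $i$-odd for some $i$. Antisymmetrizing under the corresponding reflection makes the approximants $i$-odd too. This does not increase the error, and it enlarges the range by at most one. Let $P$ be the 2-form made of the translates of the approximants. By Proposition 5.1, we can arrange that
$$\|(S-P,g_\ell)\|_{L^2}\le2\varepsilon\qquad\text{for all }\ell .$$

Suppose that $\delta_K(g_\ell)\to0$ along a subsequence. By Lemma 7.1, $\langle(F,g_\ell)(P,g_\ell)\rangle\to0$ along it. Hence $\limsup\|(F,g_\ell)\|_{L^2}\le2\varepsilon$. Since $\varepsilon$ is arbitrary, $\delta_K(g_\ell)=\|g_\ell\|^2-o(1)$ along the subsequence. This is a contradiction. ∎

### 7.2. Non-summable correlations

Fix $\phi\in C_c^\infty(\mathbb R^4)$ such that the numbers $\phi_i=\|\partial_i\phi\|_{L^2}$ satisfy $\phi_3>\phi_1+\phi_2$. Let $\alpha_\ell$ be the 1-form with value $\ell^{-1}\phi(x/\ell)$ on the edge at $x$ in direction $1$, and zero on all other edges. Let $a_\ell$ be the 3-form with the same values on the cubes in directions $1,2,3$. Put
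$$g_\ell=d\alpha_\ell,\qquad g'_\ell=d^*a_\ell .$$
Then $\|g_\ell\|_*$ and $\|g'_\ell\|_*$ are bounded, $\|g_\ell\|$ has a positive limit, and $\|d^*g_\ell\|=O(1/\ell)$.

**Lemma 7.3.** *Under the assumptions of Theorem 2.1 or Theorem 2.2,*
$$(\Phi,g'_\ell)=0,\qquad c_0:=\liminf_{\ell\to\infty}\|(\Phi,g_\ell)\|_{L^2}>0 .$$

*Proof.* The first identity holds because $d\Phi=0$.

If $N=\infty$, then $(F,g_\ell)$ is Gaussian with variance $\|g_\ell\|^2/(2\pi K)$ and is independent of $m$. Since $S$ is a function of $m$, the second claim follows.

Let $N<\infty$, and work first in a large box. Given $m$, the form $F$ is Gaussian on a coset of the group $L_0$ of exact $\mathbb A_N$-valued forms. By Lemma 3.1(2), every bounded local function $\omega$ of $m$ satisfies
$$\big\langle((F,g_\ell)-\omega)^2\big\rangle\ge\langle(F,g_\ell)^2\rangle_{L_0,K}.$$
The dual group $L_0^*$ consists of the forms $NF^*$ with integer $d^*F^*$, and the dual weight of $F^*$ is $e^{-\pi K^*\|F^*\|^2}$. Apply (3.3) and Lemma 3.2, and pass to infinite volume. This gives
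$$2\pi K\big\langle((F,g_\ell)-\omega)^2\big\rangle_{N,K}\ge\delta_{K^*}(\star g_\ell).$$
By density, the inequality also holds for $\omega=(S,g_\ell)$. Since $K^*\ge K_0$, Proposition 7.2 applies to $\star g_\ell=\pm d^*\!\star\alpha_\ell$ and completes the proof. ∎

*Proof of the non-summability in Theorems 2.1 and 2.2.* Put $\Phi^D=F-S^{\le D}$. Let $Y$ be its value on the plaquette at the origin in directions $1,2$. Suppose that $\langle YY_x\rangle$ is absolutely summable, with sum $s\ge0$. By symmetry, all six components of $\Phi^D$ then have the same property and the same sum.

Let $v_\ell$ be a first difference of $\ell^{-1}\phi(\cdot/\ell)$ in direction $i$. For each $z$, the sum $\sum_xv_\ell(x)v_\ell(x+z)$ converges to $\phi_i^2$, and it is bounded uniformly in $z$ and $\ell$. Dominated convergence gives
$$\Big\|\sum_xv_\ell(x)Y_x\Big\|_{L^2}\longrightarrow\sqrt s\,\phi_i .$$

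The three nonzero components of $g_\ell$ are such differences in directions $2,3,4$. Those of $g'_\ell$ are differences in directions $1,2,3$. The triangle inequality, Corollary 5.2 and Lemma 7.3 now yield
$$\sqrt s\,(\phi_2+\phi_3+\phi_4)\ge c_0-Ce^{-cD},\qquad\sqrt s\,(\phi_3-\phi_1-\phi_2)\le Ce^{-cD}.$$
These inequalities are incompatible for large $D$. For such $D$, therefore, $\sum_x|\langle YY_x\rangle|=\infty$.

Finally, let $O$ be the conditional expectation of $Y$ given $\theta$. Given $\theta$, the variables $F(p)$ are independent, and the law of $F(p)$ depends only on $d\theta(p)$. Thus $O$ is local and gauge-invariant. It is bounded because $Y$ grows at most linearly in $F$, and it has mean zero by symmetry. For large $|x|$, conditional independence gives $\langle OO_x\rangle=\langle YY_x\rangle$. Hence $\sum_x|\langle OO_x\rangle|=\infty$. ∎

## References

1. M. Aizenman and H. Duminil-Copin, *Marginal triviality of the scaling limits of critical 4D Ising and $\phi_4^4$ models*, Ann. of Math. 194 (2021), 163–235.
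2. M. Aizenman, M. Harel, R. Peled, and J. Shapiro, *Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models*, arXiv:2110.09498.
3. C. Bachas, *Concavity of the quarkonium potential*, Phys. Rev. D 33 (1986), 2723.
4. T. Banks, R. Myerson, and J. Kogut, *Phase transitions in abelian lattice gauge theories*, Nucl. Phys. B 129 (1977), 493.
5. M. Creutz, L. Jacobs, and C. Rebbi, *Monte Carlo study of abelian lattice gauge theories*, Phys. Rev. D 20 (1979), 1915.
6. M. Ehler, K. Gröchenig, and A. Klotz, *Quantitative estimates: How well does the discrete Fourier transform approximate the Fourier transform on $\mathbb R$?*, arXiv:2403.03810.
7. S. Elitzur, R. B. Pearson, and J. Shigemitsu, *Phase structure of discrete abelian spin and gauge systems*, Phys. Rev. D 19 (1979), 3698.
8. J. Fröhlich, R. Israel, E. H. Lieb, and B. Simon, *Phase transitions and reflection positivity I*, Comm. Math. Phys. 62 (1978), 1–34.
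9. J. Fröhlich and P. A. Marchetti, *Magnetic monopoles and charged states in four-dimensional abelian lattice gauge theories*, Europhys. Lett. 2 (1986), 933.
10. J. Fröhlich and T. Spencer, *Massless phases and symmetry restoration in abelian gauge theories and spin systems*, Comm. Math. Phys. 83 (1982), 411–454.
11. C. Garban and A. Sepúlveda, *Improved spin-wave estimate for Wilson loops in $U(1)$ lattice gauge theory*, arXiv:2107.04021.
12. J. Giansiracusa, D. Lanners, and T. Sulejmanpasic, *Emergent photons and confinement: a numerical study on $\mathbb Z_N$ lattice gauge theory*, Phys. Rev. Lett. 135 (2025), 221901.
13. J. Ginibre, *General formulation of Griffiths' inequalities*, Comm. Math. Phys. 16 (1970), 310–328.
14. A. H. Guth, *Existence proof of a nonconfining phase in four-dimensional $U(1)$ lattice gauge theory*, Phys. Rev. D 21 (1980), 2291.
15. D. Horn, M. Weinstein, and S. Yankielowicz, *Hamiltonian approach to $Z(N)$ lattice gauge theories*, Phys. Rev. D 19 (1979), 3715.
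16. C. King, *Deconfining phase transition in the $U(1)$ model with Wilson's action*, Comm. Math. Phys. 105 (1986), 675–690.
17. C. B. Lang and P. Petreczky, *$U(1)$ gauge theory with Villain action on spherical lattices*, arXiv:hep-lat/9607038.
18. M. Nguyen, T. Sulejmanpasic, and M. Ünsal, *Phases of theories with $\mathbb Z_N$ 1-form symmetry, and the roles of center vortices and magnetic monopoles*, Phys. Rev. Lett. 134 (2025), 141902.
19. K. Osterwalder and E. Seiler, *Gauge field theories on a lattice*, Ann. Physics 110 (1978), 440–471.
20. O. Regev and N. Stephens-Davidowitz, *An inequality for Gaussians on lattices*, SIAM J. Discrete Math. 31 (2017), 749–757.
21. A. Ukawa, P. Windey, and A. H. Guth, *Dual variables for lattice gauge theories and the phase structure of $Z(N)$ systems*, Phys. Rev. D 21 (1980), 1013.
22. S. Yamaguchi, *Non-invertible symmetries and emergent Maxwell theories in four-dimensional $\mathbb Z_N$ lattice gauge theories*, arXiv:2612.03296.
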